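\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Fr}{\mathcal F}
\newcommand{\Sr}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{{\bf 1}_{\{#1\}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{The scaling limit of three-speed ballistic annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize \noindent{\slshape\bfseries Abstract.}
Particles start from a renewal process on the line with i.i.d.\ symmetric speeds in $\{-1,0,1\}$, and annihilate in pairs when they meet. The system is critical when the proportion of static particles is $1/4$. We prove that the whole space-time evolution has a scaling limit at, near and below this point, and we compute all its correlation functions at a fixed time. The limit is the same for all atomless spacing laws of mean one. At criticality it is a self-similar annihilation of three measures carried by sets of dimension $1/3$. For Poisson initial positions, we prove that the critical limit is independent of the Brownian motions which describe the fluctuations of the initial condition, although the dynamics is deterministic.
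\par}

\section{Introduction}

Ballistic annihilation is quickly described. Put a particle at each point of a stationary renewal process on $\R$, give the particles independent speeds, and let them travel in straight lines. Whenever two of them meet, remove both. We are concerned with the speed law
\[\tfrac{1-p}2\delta_{-1}+p\,\delta_0+\tfrac{1-p}2\delta_1,\]
and with what the system looks like at large distances and times.

Sidoravicius and Tournier~\cite{ST} proved that static particles can survive when $p>1/3$ (see also~\cite{dygert}). They also showed simulated space-time pictures of the system around the predicted threshold $1/4$. In this paper we find the limit of such pictures. Divide space and time by $n$ and, at $p=1/4$, give each particle mass $n^{-1/3}$. In Section~\ref{sec:limit} we prove that the resulting process converges, and so does the union of the trajectories. The limit consists of three fractal measures which travel at speeds $-1,0,1$ and cancel equal masses on contact. The window $p=\frac14+\frac\lambda2n^{-1/3}$ gives a one-parameter family of limits, and every fixed $p<1/4$ gives the same limit as $p=0$.

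In the limit, the state at any positive time determines the future, so one may ask where the randomness comes from. For $p=0$ it comes from the central limit theorem: the limit is a function of the Brownian motion obtained by summing the initial speeds~\cite{BF}. In Section~\ref{sec:indep} we show, for Poisson initial positions, that at $p=1/4$ the limit is \emph{independent} of this Brownian motion. The reason is that the critical system amplifies a left-right imbalance too slowly to feel Gaussian fluctuations. The rate of amplification is given by an exponent that we characterize as the root of an explicit equation.

The model comes from physics~\cite{EF,BRL}. The value $1/4$ was predicted by Krapivsky, Redner and Leyvraz~\cite{KRL}. Piasecki~\cite{piasecki} observed that the law of the surviving particles factorizes over nearest neighbors. On this basis Droz, Rey, Frachebourg and Piasecki~\cite{DRFP} computed the densities in the Poisson case, and found the critical decay $t^{-2/3}$. The phase transition was proved by Haslegrave, Sidoravicius and Tournier~\cite{HST}, together with the asymptotics of the densities for exponentially integrable spacings. Haslegrave and Tournier~\cite{HT} extended the underlying exact formulas, and Junge and Lyu~\cite{JL} studied asymmetric laws. As far as we know, a limit of the process itself had been obtained only for two speeds, where the system is encoded by a random walk; see Belitsky and Ferrari~\cite{BF}, and~\cite{KZ} for a continuum two-speed dynamics.

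From this theory we use one result, the quartic equation~\eqref{eq:quartic} for the first hitting time of a point. Our main tool is a deterministic identity, Lemma~\ref{lem:pair}, which expresses the joint survival of two particles through one-sided survival events. Combined with the factorization, it gives correlations of every order. The identity holds for arbitrary speeds, but we only carry out the asymptotic analysis for three. In particular, we do not address the question of~\cite{ST} on survival on the half-line for general symmetric laws.

\section{Definitions and basic properties}\label{sec:def}

Let $m$ be an atomless probability measure on $(0,\infty)$ with mean $1$. Let $(x_i)_{i\in\Z}$ be the points, in increasing order, of a stationary renewal process with spacing law $m$. The speeds $(v_i)_{i\in\Z}$ are i.i.d.\ and independent of the positions. They take the values $-1,0,1$, also written $-,0,+$, with probabilities $p_-,p_0,p_+$. The system is \emph{symmetric with parameter $p$} if $p_0=p<1$ and $p_\pm=r:=(1-p)/2$.

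The \emph{line} of particle $i$ is $t\mapsto x_i+v_it$. Since $m$ has no atoms, almost surely no two crossings of lines happen at the same time, and we always assume this. A particle is \emph{alive} at time $t$ if it is not annihilated during $[0,t]$. The \emph{system $[i,j]$} is the one started from the particles $i,\dots,j$ alone. We shall use four elementary properties.
\begin{itemize}
\item \emph{Locality.} The configuration in an interval $J$ at time $t+h$ is a function of the configuration at time $t$ in the closed $h$-neighborhood $J^h$ of $J$.
\item \emph{Separation.} Living particles keep their order. If two are alive at time $t$ and the left one has the smaller speed, their distance exceeds $t$. So in an interval of length less than $t$, the speeds come in the order $+,0,-$.
\item \emph{Screening.} Nothing crosses the trajectory of a living particle. Hence, for $i\le k\le j$, particle $k$ is alive at time $t$ in $[i,j]$ if and only if it is alive in both $[i,k]$ and $[k,j]$. In that case $[i,j]$ evolves until time $t$ as these two systems side by side.
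\item \emph{Deletion.} Deleting one particle from a finite system changes each later configuration by exactly one particle. Indeed, when the extra particle collides, its partner becomes the extra particle of the other system.
\end{itemize}

Let $n\to\infty$ along a sequence of positive reals, and consider symmetric systems with parameters $p=p_n$. Given masses $\eps=\eps_n\to0$, put
\[\rho^{n,v}_t=\eps\sum_{i:\ v_i=v,\ i\text{ alive at time }nt}\delta_{x_i/n+vt},\qquad \rho^n_t=(\rho_t^{n,+},\rho_t^{n,0},\rho_t^{n,-}).\]
Measures carry the vague topology, and processes the Skorokhod topology on the time interval $(0,\infty)$. The support of a triple is the union of the three supports. We assume that
\begin{equation}\label{eq:H}
\kappa_n:=2pn\eps^3\to\kappa\in[0,\infty),\quad \lambda_n:=\tfrac12(4p-1)n\eps^2\to\lambda\in\R,\quad\text{with $\kappa>0$ or $\lambda<0$.}
\end{equation}
There are two main examples. In the critical window, $p=\frac14+\frac\lambda2n^{-1/3}$, $\eps=n^{-1/3}$ and $\kappa=\frac12$. Below the window, $(1-4p)n^{1/3}\to\infty$, $\eps=((1-4p)n)^{-1/2}$ and $(\kappa,\lambda)=(0,-\frac12)$.

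We now define the limiting dynamics. Call a triple $\nu=(\nu^+,\nu^0,\nu^-)$ of finite measures \emph{ordered} if $\nu^v\otimes\nu^w(\{(x,y):x>y\})=0$ whenever $v>w$. Let $\nu$ be ordered, and either atomless or made of particles of equal mass. For $u\ge0$ put
\begin{align*}
\ell(u)&=\sup_y\min\{\nu^+([y-u,\infty)),\ \nu^0((-\infty,y])\},\\
\ell'(u)&=\sup_y\min\{\nu^0([y,\infty)),\ \nu^-((-\infty,y+u])\}.
\end{align*}
Given $h\ge0$, let $\tau$ be the first $u\le h$ such that $\ell(u)+\ell'(u)=\nu^0(\R)$, and $\tau=h$ if there is none. Define $\Phi_h\nu$ by three operations.
\begin{enumerate}[(i)]
\item Remove mass $\ell(\tau)$ from the right end of $\nu^+$ and from the left end of $\nu^0$. Remove mass $\ell'(\tau)$ from the right end of $\nu^0$ and from the left end of $\nu^-$. Call the result $\tilde\nu$.
\item Remove mass $\sup_y\min\{\tilde\nu^+([y-h,\infty)),\tilde\nu^-((-\infty,y+h])\}$ from the right end of $\tilde\nu^+$ and from the left end of $\tilde\nu^-$.
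\item Translate the three measures by $h$, $0$ and $-h$ respectively.
\end{enumerate}
For particles, this is the true evolution during time $h$. Indeed, the static particles are consumed in order from both sides, and once they are exhausted the moving particles pair off in order.

A \emph{continuum annihilation} is a vaguely continuous family $(\rho_t)$ of triples of atomless Radon measures with the following property. For every time $s$, every $h\in[0,s/5]$ and every open interval $J$ of length at most $s/2$, the triple $\rho_s|_{J^h}$ is ordered, and $\rho_{s+h}$ agrees on $J$ with $\Phi_h(\rho_s|_{J^h})$. By iteration, $\rho_s$ determines $\rho_t$ for all $t>s$, and locality holds.

\section{Convergence for symmetric distributions}\label{sec:limit}

For $z>0$, let $a(z)$ be the unique positive root of
\begin{equation}\label{eq:cubic}
\kappa a^3-\lambda a^2=z.
\end{equation}
Define measures $A$ and $G$ on $(0,\infty)$ by
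\begin{equation}\label{eq:AG}
\int xe^{-zx}A(dx)=a'(z),\qquad\int xe^{-zx}G(dx)=\frac1{2a(z)},
\end{equation}
and put, for $t>0$,
\begin{align*}
a_t(z)&=a(z)+\int_t^\infty e^{-zx}A(dx),\\
b_t(z)&=\frac\kappa4a_t(z)^2+\frac{3\kappa}4a(z)^2-\lambda a(z)+\int_{2t}^\infty e^{-zx}G(dx).
\end{align*}
Lemma~\ref{lem:asymp} will show that $A$ and $G$ exist, and that $a_t$ and $b_t$ extend to entire functions. With $t$ left implicit, let
\[w_+(z,z')=b_t(z'),\qquad w_0(z,z')=\frac\kappa2a_t(z)a_t(z'),\qquad w_-(z,z')=b_t(z).\]

\begin{theorem}\label{thm:limit}
Assume~\eqref{eq:H}. Then $(\rho^n_t)_{t>0}$ converges in law to a continuum annihilation $(\rho_t)_{t>0}$, whose law depends only on $(\kappa,\lambda)$.
\begin{enumerate}[a)]
\item The law of $\rho_t$ is determined by its moments, which are as follows. Let $v_1,\dots,v_k$ be speeds, and let $f$ be smooth with compact support in $\{q_1<\dots<q_k\}$. Then
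\begin{equation}\label{eq:moments}
\E\int f\,d\rho_t^{v_1}\cdots d\rho_t^{v_k}=\int F(z)\prod_{j=1}^kw_{v_j}(z_{j-1},z_j)\prod_{j=1}^{k-1}\frac{dz_j}{2\pi i\,z_j},
\end{equation}
where $z_0=z_k=0$, the other $z_j$ run over the line $\re z_j=1$, and
\[F(z)=\int_{\R^k} f(y_1+v_1t,\dots,y_k+v_kt)\,e^{\sum_{j=1}^{k-1}z_j(y_{j+1}-y_j)}\,dy.\]
\item Let $\Sr$ be the closure in $\R\times(0,\infty)$ of $\{(q,t):q\in\supp\rho_t\}$. Define $\Sr^n$ likewise from $\rho^n$, so that it is the rescaled union of all trajectories. If $\kappa>0$, then $(\rho^n,\Sr^n)$ converges in law to $(\rho,\Sr)$, closed sets being given the Fell topology.
\item In the critical case $(\kappa,\lambda)=(\frac12,0)$, the process $(c^{-1/3}\rho_{ct}(c\,\cdot))_{t>0}$ has the law of $\rho$ for every $c>0$. For each $t$ and $v$, the support of $\rho^v_t$ has Hausdorff dimension $1/3$ almost surely.
\end{enumerate}
\end{theorem}

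The proof rests on four lemmas. The first reduces the problem to a single time, and the others compute the law at that time.

\begin{lemma}\label{lem:stable}
Let $s>0$. Consider a deterministic sequence of rescaled particle configurations $\rho^n_s$ which satisfy the separation property and converge to an atomless triple $\rho_s$. Then their evolutions converge, locally uniformly on $[s,\infty)$, to a continuum annihilation started from $\rho_s$.
\end{lemma}

\begin{proof}
We first show that $\Phi_{h_n}\nu_n\to\Phi_h\nu$ if $h_n\to h$ and if the ordered particle triples $\nu_n$ converge weakly to an atomless $\nu$. The triple $\nu$ is ordered, and the distribution functions converge uniformly. Hence $\ell_n$ and $\ell'_n$ converge uniformly to $\ell$ and $\ell'$, which are continuous, nondecreasing and zero at $0$. For particles as well as for atomless triples,
\[\ell(\tau)+\ell'(\tau)=\min\{\ell(h)+\ell'(h),\ \nu^0(\R)\}.\]
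Therefore the sum of $\ell(\tau_n)-\ell(\tau)$ and $\ell'(\tau_n)-\ell'(\tau)$ tends to $0$. These two differences have the same sign, so each tends to $0$. Thus the masses removed in (i) converge, and the distribution functions of $\tilde\nu_n$ converge uniformly. The same then follows for (ii) and (iii).

Now let $h_n\to h$ in $[0,s/5]$ and $|J|\le s/2$. By separation, $\rho_s^n|_{J^{h_n}}$ is ordered, and it converges weakly to $\rho_s|_{J^h}$. By locality, $\rho^n_{s+h_n}$ converges on $J$ to $\Phi_h(\rho_s|_{J^h})$. Since $(h_n)$ is arbitrary, this gives uniform convergence on $[s,6s/5]$ to a continuous limit. Each limit measure is dominated by a translate of an initial one, so it is atomless. Separation persists in time. We may therefore restart the argument from any time already reached.
\end{proof}

Fix $t$. For $i\le j$, let $R(i,j)$ be the indicator that $i$ is alive at time $t$ in the system $[i,j]$, and $L(i,j)$ the indicator that $j$ is. Both are $0$ if $i>j$. Put $\Pi(i,j)=R(i,j)L(i,j)$.

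\begin{lemma}\label{lem:pair}
If $i<j$ and $x_i+v_it<x_j+v_jt$, then
\begin{equation}\label{eq:pair}
\Pi(i,j)=\sum_{k<l}\big(R(i,k)-R(i,k-1)\big)\big(L(l,j)-L(l+1,j)\big).
\end{equation}
\end{lemma}

\begin{proof}
Call $S(i,j)$ the right-hand side. Only terms with $i\le k<l\le j$ contribute, so we may work in a finite system, and $S(i,j)=0$ for $i\ge j$. Let $t$ increase. At $t=0$, both sides of~\eqref{eq:pair} equal $1$ for all $i<j$. They can change only when two lines cross, and we argue by induction over the crossings.

Suppose the lines of $b<c$ cross at time $\tau$, and let $T$ be the value of $\Pi(b,c)$ just before $\tau$. In a system containing both, $b$ and $c$ annihilate at $\tau$ exactly when both are still alive. By screening, the only changes at $\tau$ are
\begin{equation}\label{eq:jump}
R(b,k)\mapsto R(b,k)-T\,R(c,k),\qquad L(l,c)\mapsto L(l,c)-T\,L(l,b).
\end{equation}
Take $i<j$ whose lines have not crossed by time $\tau$, so that $(i,j)\ne(b,c)$. If $i\ne b$ and $j\ne c$, nothing changes. If $i=b$, then $S(b,j)$ decreases by $T\,S(c,j)$. For $j<c$ this is $0$, and $\Pi(b,j)$ does not change either. For $j>c$, screening shows that $\Pi(b,j)$ decreases by $T\,\Pi(c,j)$. The lines of $c$ and $j$ have not crossed, because those of $b$ and $c$ coincide at time $\tau$. So $\Pi(c,j)=S(c,j)$ by induction, and the two decrements agree. The case $j=c$ is symmetric.
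\end{proof}

We now take expectations. In the following definitions we use the Palm version of the process, with $x_0=0$. Put
\[\phi_v(t,z)=\sum_{k\ge0}\E\big[(R(0,k)-R(0,k-1))e^{-zx_k}\,\big|\,v_0=v\big],\]
and define $\psi_v(t,z)$ in the same way from the terms $(L(-k,0)-L(-k+1,0))e^{-z|x_{-k}|}$. By locality, these are Laplace transforms of finite signed measures on $[0,2t]$. At $z=0$ they are the probabilities of being alive at time $t$ in the two half-line systems. For $z>0$ they also make sense at $t=\infty$. In the symmetric case $\psi_v=\phi_{-v}$. Let
\[W_v(z,z')=p_v\psi_v(t,z)\phi_v(t,z'),\qquad \hat m(z)=\int e^{-zx}m(dx),\qquad\zeta=\frac1{\hat m}-1,\]
so that $1/\zeta=\sum_{k\ge1}\hat m^k$ for $\re z>0$.

Let $\alpha$ be the possibly defective law of the starting point of the first particle to reach $0$ in the system $[1,\infty)$. Let $\beta$ be the law of the corresponding distance on the left. Finally, let
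\[g(dx)=\sum_{j\ge1}\P\big(v_0=+,\ v_j=-,\ 0\text{ and }j\text{ annihilate each other in }[0,j],\ x_j\in dx\big).\]
These measures are atomless. We write $\alpha_t=\int_0^te^{-zx}\alpha(dx)$ and $\hat\alpha=\alpha_\infty$, and similarly for other measures. The next lemma does not assume symmetry. Its part b) is a form of the factorization of~\cite{piasecki}, and its part c) is a Laplace transform version of balance equations from~\cite{HST,JL}.

\begin{lemma}\label{lem:exact}\
\begin{enumerate}[a)]
\item Formula~\eqref{eq:moments} holds for the counting measures of the particles alive at time $t$, with $W_v$ in place of $w_v$ and $dz_j/\zeta(z_j)$ in place of $dz_j/z_j$. Any vertical lines in the open right half-plane may serve as contours.
\item If $p_v>0$, the particles of speed $v$ alive at time $t$ form a stationary renewal process of intensity $W_v(0,0)$. Its renewal measure $U_v$, including the atom at $0$, satisfies $\hat U_v(z)=1+W_v(z,z)/\zeta(z)$.
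\item We have $\phi_-=\psi_+=1$, $\phi_0=1-\alpha_t$, $\psi_0=1-\beta_t$, and
\begin{equation}\label{eq:psi}
p_-\psi_-(t,z)=p_--p_0\int_0^t(1-\beta_u)\,d\alpha_u-g_{2t},\qquad p_-\psi_-(\infty,z)=\frac{\zeta\hat\alpha}{1-\hat\alpha}\quad(z>0).
\end{equation}
The same formulas hold for $p_+\phi_+$, with $p_+$ in place of $p_-$ and with $\alpha,\beta$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
a) By screening, the indicator that $i_1<\dots<i_k$ are all alive is
\[L(-\infty,i_1)\,\Pi(i_1,i_2)\cdots\Pi(i_{k-1},i_k)\,R(i_k,\infty).\]
On the support of $f$ the lines of these particles have not crossed, so each $\Pi$ may be replaced by the sum~\eqref{eq:pair}. Given the speeds of $i_1,\dots,i_k$, the factors depend on disjoint sets of spacings and speeds. The same is true of the two factors in each term of~\eqref{eq:pair}, and between those two lies an arbitrary positive number of free spacings. Sum over the indices, using Campbell's formula for $i_1$. The starting point of $i_1$ receives Lebesgue measure, with weight $\psi_{v_1}(t,0)\phi_{v_k}(t,0)\prod_jp_{v_j}$. The initial distance from $i_j$ to $i_{j+1}$ receives the signed measure with Laplace transform $\phi_{v_j}\psi_{v_{j+1}}/\zeta$. Fourier inversion in these $k-1$ distances gives the formula.

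b) Condition on particle $0$ having speed $v$ and being alive. The event that the next such particle is $j$ is the intersection of an event of the system $[0,j]$, which includes $v_j=v$, with $\{R(j,\infty)=1\}$. So the configuration to the right of $j$ has the same conditional law as that to the right of $0$, independently of $[0,j]$. This is the renewal property. Parallel lines never cross, so the computation in a) gives $\hat U_v$.

c) Particles starting to the right of a left-mover cannot catch it, so $\phi_-=1$. In general, sum the jumps~\eqref{eq:jump} of $R(0,\cdot)$ over the crossings up to time $t$. By independence,
\[\phi_v(t,z)=1-\sum_{c\ge1}\E\big[T_c\ind{\tau_c\le t}e^{-zx_c}\phi_{v_c}(\tau_c,z)\,\big|\,v_0=v\big],\]
where $T_c$ indicates that $0$ and $c$ annihilate each other in $[0,c]$, and $\tau_c=x_c/(v-v_c)$. Consider the measure $\sum_c\E[T_c;\,v_0=v,\,v_c=w,\,x_c\in dx]$. For $(v,w)=(0,-)$, $(+,0)$ and $(+,-)$ it equals $p_0\alpha$, $p_0\beta$ and $g$ respectively. This gives $\phi_0$ and $\phi_+$, and the mirror argument gives the functions $\psi_v$.

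Finally, particle $k$ reaches $0$ in $[1,\infty)$ if and only if $v_k=-$ and $L(1,k)=1$ at $t=\infty$. By screening, the starting points of these particles form a renewal process with step law $\alpha$. Summing $e^{-zx_k}$ over them and taking expectations gives $\hat\alpha/(1-\hat\alpha)$. Writing $L(1,k)=\sum_{l=1}^k(L(l,k)-L(l+1,k))$, the same expectation is $p_-\psi_-(\infty,z)/\zeta$.
\end{proof}

We return to symmetric systems, where $\beta=\alpha$. By~\cite[Corollary~3]{HT}, which extends~\cite[Theorem~2]{HST}, we have $p\hat m\hat\alpha^4-(1+2p)\hat m\hat\alpha^2+2\hat\alpha-(1-p)\hat m=0$ for $z>0$. Equivalently,
\begin{equation}\label{eq:quartic}
2\zeta\hat\alpha=(1-\hat\alpha)^2\big(1-p(1+\hat\alpha)^2\big).
\end{equation}
Let $W^n_v(z,z')=n\eps\,W_v(z/n,z'/n)$, with $W_v$ taken at time $nt$. Constants $C$ may depend on $t$, but not on $n$.

\begin{lemma}\label{lem:asymp}
Assume~\eqref{eq:H}. The measures $A$ and $G$ exist, the functions $a_t$ and $b_t$ are entire, and $W^n_v\to w_v$ pointwise. When $\re z,\re z'\ge0$,
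\[|\phi_0(nt,z/n)|\le C\eps(1+|z|),\qquad |W^n_v(z,z')|\le C(1+|z|+|z'|)^2.\]
\end{lemma}

\begin{proof}
For $z>0$ put $a^n(z)=(1-\hat\alpha(z/n))/\eps$, so that $0<\eps a^n<1$. Equation~\eqref{eq:quartic} reads
\[(1-\eps a^n)\,n\zeta(z/n)=\kappa_n(a^n)^3\big(1-\tfrac14\eps a^n\big)-\lambda_n(a^n)^2.\]
Since $m$ has mean $1$, we have $n\zeta(z/n)\to z$. By~\eqref{eq:H}, the sequence $a^n(z)$ is then bounded, and its limit points solve~\eqref{eq:cubic}. Hence $a^n\to a$.

As $\alpha$ is atomless, Lemma~\ref{lem:exact}~c) gives
\begin{equation}\label{eq:phiplus}
r\phi_+(t,z)=r-\tfrac p2+\tfrac p2\phi_0(t,z)^2-g_{2t}.
\end{equation}
Put $b^n(z)=n\eps(r-\frac p2-\hat g(z/n))$. Taking $t=\infty$ in~\eqref{eq:phiplus} and using~\eqref{eq:psi}, we find
\[b^n=\frac{(1-\eps a^n)\,n\zeta(z/n)}{a^n}-\frac{\kappa_n}4(a^n)^2\ \longrightarrow\ \frac za-\frac\kappa4a^2=\frac{3\kappa}4a^2-\lambda a.\]
Since $a'=1/(3\kappa a^2-2\lambda a)$, the derivative of this limit is $1/(2a)$.

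Let $A^n(dx)=\eps^{-1}\alpha(n\,dx)$ and $G^n(dx)=n\eps\,g(n\,dx)$. The functions $a^n$ and $b^n$ are concave, so their derivatives converge too. These derivatives are the Laplace transforms of $xA^n(dx)$ and $xG^n(dx)$. By the continuity theorem~\cite[XIII.1]{feller}, the measures $xe^{-x}A^n(dx)$ and $xe^{-x}G^n(dx)$ converge weakly on $[0,\infty)$, to finite measures with transforms $a'(1+z)$ and $1/(2a(1+z))$. In particular $a$ extends analytically to $\re z>0$, where it still solves~\eqref{eq:cubic}. So $|a(1+iy)|\to\infty$ as $|y|\to\infty$, and the Fourier transforms of both limit measures vanish at infinity. These measures therefore have no atoms, at $0$ or elsewhere. This defines $A$ and $G$ satisfying~\eqref{eq:AG}.

For every complex $z$ we have
\begin{align*}
\eps^{-1}\phi_0(nt,z/n)&=a^n(1)+\int_t^\infty e^{-x}\,dA^n+\int_0^t(e^{-x}-e^{-zx})\,dA^n,\\
n\eps\,r\phi_+(nt,z/n)&=\frac{\kappa_n}{4\eps^2}\phi_0(nt,z/n)^2+b^n(1)+\int_{2t}^\infty e^{-x}\,dG^n+\int_0^{2t}(e^{-x}-e^{-zx})\,dG^n.
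\end{align*}
Each integrand, divided by $xe^{-x}$, is bounded and has at most one discontinuity. So the right-hand sides converge to entire functions, which equal $a_t$ and $b_t$ on $(0,\infty)$. The bounds follow from $|e^{-x}-e^{-zx}|\le(1+|z|)x$ for $\re z\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Fix $t$. After rescaling, Lemma~\ref{lem:exact}~a) becomes
\begin{equation}\label{eq:momentsn}
\E\int f\,d\rho_t^{n,v_1}\cdots d\rho_t^{n,v_k}=\int F(z)\prod_{j=1}^kW^n_{v_j}(z_{j-1},z_j)\prod_{j=1}^{k-1}\frac{dz_j}{2\pi i\,n\zeta(z_j/n)},
\end{equation}
with $\re z_j=1$ for $0<j<k$. On these lines $F$ decays faster than any power, $n\zeta(z/n)\to z$, and $|1/\zeta(z/n)|\le1/\zeta(1/n)$. By Lemma~\ref{lem:asymp} and dominated convergence, \eqref{eq:momentsn} tends to the right-hand side of~\eqref{eq:moments}.

Next, Lemmas~\ref{lem:exact}~b) and~\ref{lem:asymp} give
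\begin{equation}\label{eq:U}
\eps\,\hat U_v(z/n)\to w_v(z,z)/z\qquad(z>0).
\end{equation}
As $z\to\infty$, we have $a(z)=O(z^{1/3})$ if $\kappa>0$ and $a(z)=O(z^{1/2})$ if $\kappa=0$. In both cases $w_v(z,z)=O(z^{2/3})$. Since $U_v([0,n\delta])\le e\,\hat U_v(1/(n\delta))$, it follows that $\limsup_n\eps U_v([0,n\delta])\le C\delta^{1/3}$ for $\delta\le1$. Let $I$ be an interval of length $\delta$. Ordering $k$ particles of $I$ from left to right and using the renewal property, we obtain
\[\limsup_n\E[\rho^{n,v}_t(I)^k]\le k!\,C^k\delta^{1+(k-1)/3}.\]
So $(\rho^n_t)_n$ is tight, and all its local moments are uniformly integrable. Any limit point has a finite exponential moment on each bounded set, so its moments determine its law. By the case $k=2$, it is atomless. Hence its moment measures do not charge the diagonals, and they are determined by~\eqref{eq:moments}. Thus $\rho^n_t$ converges in law, and a) holds.

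By Skorokhod's representation and Lemma~\ref{lem:stable}, $(\rho^n_t)_{t\ge s}$ converges in law for each $s>0$. The limit is the continuum annihilation started from a triple with the law just found at time $s$. These limits are consistent as $s$ decreases, and they define $(\rho_t)_{t>0}$.

We turn to b). Since $\kappa>0$ and $b_t(z)\ge z/a(z)$, we have $w_v(z,z)>0$ for all $v$ and $z>0$. By~\eqref{eq:U}, the rescaled distance covered in $\lceil u/\eps\rceil$ steps of the renewal process has Laplace transform
\begin{equation}\label{eq:sub}
\big(1-1/\hat U_v(z/n)\big)^{\lceil u/\eps\rceil}\longrightarrow\exp\big(-uz/w_v(z,z)\big).
\end{equation}
The limit tends to $1$ as $u\to0$. Let $I$ be a compact interval, and apply this from the first living particle of speed $v$ in $I$. For every $\delta>0$ we get
\[\lim_{u\to0}\limsup_n\P\big(\rho_t^{n,v}(I)>0,\ \rho_t^{n,v}(I^\delta)<u\big)=0.\]
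Take a coupling in which $\rho^n\to\rho$ almost surely. The last display implies that the probability of $\{\rho_t^{n,v}(I)>0,\ \rho^v_t(I^\delta)=0\}$ tends to $0$. By Borel--Cantelli and a diagonal argument, every subsequence has a further subsequence along which the following holds almost surely: for each rational $s$, all accumulation points of the sets $\supp\rho^n_s$ lie in $\supp\rho_s$.

Along this subsequence, suppose that $(q_n,t_n)\in\Sr^n$ accumulate at $(q,t)$, with $t>0$. For rational $s\in(0,t)$, the corresponding particles were alive at rescaled time $s$, within distance $t_n-s$ of $q_n$. So $(q,t)$ is within distance $2(t-s)$ of $\Sr$. Letting $s\uparrow t$ gives $(q,t)\in\Sr$. Conversely, vague convergence shows that every point of $\Sr$ is a limit of points of $\Sr^n$. This proves b).

For c), take $p=1/4$ and $\eps=n^{-1/3}$. Self-similarity follows by replacing $n$ with $cn$. Here $a(z)=(2z)^{1/3}$, so $A$ and $G$ are the L\'evy measures of the stable exponents $a$ and $\frac38a^2$. The mean densities are therefore
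\begin{equation}\label{eq:dens}
w_0(0,0)=\frac{2^{2/3}}{4\Gamma(2/3)^2}\,t^{-2/3},\qquad w_\pm(0,0)=\frac12w_0(0,0)+\frac3{8\Gamma(1/3)}\,t^{-2/3}.
\end{equation}
Let $T_n$ be the first atom of $\rho^{n,v}_t$ to the right of $0$. Computing $\E\int_0^\infty e^{-zq}\rho_t^{n,v}(dq)$ in two ways gives $\E[e^{-zT_n}]\,\eps\hat U_v(z/n)=W^n_v(0,0)/z$. So $T_n$ converges in law to a finite variable $T$ with transform $w_v(0,0)/w_v(z,z)$. By~\eqref{eq:sub}, the restriction of $\rho^v_t$ to $(0,\infty)$ is distributed as the occupation measure of a subordinator with exponent $z/w_v(z,z)$, started from an independent copy of $T$. This exponent is asymptotic to a constant times $z^{1/3}$ at infinity. The Hausdorff dimension of the closed range of a subordinator is the lower index of its exponent at infinity~\cite[Chapter~5]{bertoin}, here $1/3$. Stationarity extends this to the whole line.
\end{proof}

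\section{Independence at the critical point}\label{sec:indep}

In this section the initial positions form a Poisson process, $p=1/4$ and $\eps=n^{-1/3}$. Thus $m$ is the exponential law, $\zeta(z)=z$ and $r=3/8$. For an interval $I$, let
\[B^n_v(I)=n^{-1/2}\big(\#\{i:v_i=v,\ x_i\in nI\}-p_vn|I|\big).\]
The triple $B^n$ converges in law to the increments $B$ of three independent Brownian motions, with variances $p_v$ per unit length.

\begin{theorem}\label{thm:indep}
The pair $(\rho^n,B^n)$ converges in law to $(\rho,B)$, where $\rho$ and $B$ are independent.
\end{theorem}

The main step is to bound the response of the system to a small asymmetry. Take $p_0=1/4$, $p_-=r+h$ and $p_+=r-h$, and denote by $\partial$ the derivative in $h$ at $h=0$. The probability of an event involving $j$ particles has a derivative of order at most $j$. So $\eta:=\partial\alpha$ is a signed measure dominated by $C\sum_jjm^{*j}$, and the Laplace transforms of Lemma~\ref{lem:exact} may be differentiated term by term. Reflection changes $h$ into $-h$, so
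\[\partial\beta=-\eta,\qquad\partial g=0,\qquad\partial(p_+\phi_+)=-\partial(p_-\psi_-).\]

For $0\le\theta<1/3$, define
\[H(\theta)=\frac14\int_0^1\frac{(1+y)^\theta-1}{y^{4/3}}\,dy+\frac1{12}\int_1^\infty\frac{(1+y)^\theta-1}{y^{4/3}}\,dy-\frac12.\]
This function increases continuously from $-1/2$ to $+\infty$, so it has a unique zero $\theta_*$. Numerically $\theta_*\approx0.21$, but we only need that $\theta_*>1/6$. To check this, use $(1+y)^{1/6}\le1+y/6$ in the first integral and $1+y\le2y$ in the second:
\[H(1/6)\le\tfrac1{16}+\tfrac1{12}\big(6\cdot2^{1/6}-3\big)-\tfrac12<\tfrac1{16}+\tfrac13-\tfrac12<0.\]

\begin{lemma}\label{lem:response}
The measure $\eta$ is positive. The estimate $\eta([0,x])=O(x^{1/3-\theta})$ as $x\to\infty$ holds for every $\theta<\theta_*$, and for no $\theta>\theta_*$.
\end{lemma}

\begin{proof}
Differentiate the first formula in~\eqref{eq:psi} and integrate by parts. This gives
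\begin{equation}\label{eq:dpsi}
\partial(p_-\psi_-)(t,z)=1-\tfrac14(1-\alpha_t)\eta_t-\tfrac12\int_0^t\eta_u\,d\alpha_u.
\end{equation}
At $t=\infty$, the second formula in~\eqref{eq:psi} then yields
\begin{equation}\label{eq:eta}
\Big(\frac z{(1-\hat\alpha)^2}+\frac{1-\hat\alpha}4\Big)\hat\eta=1-\frac12\iint_{u<y}e^{-z(u+y)}\,\eta(du)\alpha(dy).
\end{equation}
At $p=1/4$, equations~\eqref{eq:quartic} and~\eqref{eq:psi} give
\[\frac z{(1-\hat\alpha)^2}+\frac{1-\hat\alpha}4=\frac{3-3\hat\alpha^2}{8\hat\alpha},\qquad1+z=\frac{3+6\hat\alpha^2-\hat\alpha^4}{8\hat\alpha},\qquad\hat g=\frac{3\hat\alpha-\hat\alpha^3}8.\]
So the coefficient of $\hat\eta$ in~\eqref{eq:eta} equals $1+z-\frac34\hat\alpha-\hat g$. Introduce
\[J_u(dy)=\big(\tfrac34-\tfrac12\ind{y>u}\big)\alpha(dy)+g(dy),\qquad Pf(u)=\iint f(u+y+x)\,J_u(dy)\,m(dx).\]
Since $\hat m=1/(1+z)$, equation~\eqref{eq:eta} says exactly that $\eta=m+\eta P$.

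The key point is that $J_u$ is a positive measure. From $1-\hat\alpha(z)\sim(2z)^{1/3}$ as $z\to0$, we see that $\alpha$ has mass $1$ and $g$ has mass $1/4$. Thus $J_u$ has mass $1-\frac12\bar\alpha(u)$, where $\bar\alpha(u)=\alpha((u,\infty))$, and $P$ is the kernel of a killed Markov chain. We have $\int e^{-x}\,d(|\eta|P^k)\le2^{-k}\int e^{-x}\,d|\eta|$, so iteration gives
\[\eta=\sum_{k\ge0}mP^k\ge0.\]

By Karamata's theorem~\cite[XIII.5]{feller}, $\bar\alpha(u)\sim cu^{-1/3}$ for some $c>0$. Also $\frac14-\hat g=\frac18(1-\hat\alpha)^2(2+\hat\alpha)$, so $g((u,\infty))=O(u^{-2/3})$. Let $f_\theta(u)=u^\theta$ with $0<\theta<1/3$. Then
\[(Pf_\theta-f_\theta)(u)=\iint\big((u+y+x)^\theta-u^\theta\big)J_u(dy)\,m(dx)-\tfrac12u^\theta\bar\alpha(u).\]
Dropping $x$ and the part $g$ of $J_u$ changes the integral by $O(u^{\theta-2/3})$. In the rest, scale $y$ by $u$. The tails of $\alpha(u\,dy)/\bar\alpha(u)$ converge to $y^{-1/3}$ and are bounded by $Cy^{-1/3}$. Integration by parts and dominated convergence therefore give
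\begin{equation}\label{eq:drift}
(Pf_\theta-f_\theta)(u)=(H(\theta)+o(1))\,u^\theta\bar\alpha(u)\qquad(u\to\infty).
\end{equation}

Let $0<\theta<\theta_*$ and $V(u)=(u+u_0)^\theta$, with $u_0$ large. Since $J_u\le J_{u+u_0}$, there is $c'>0$ such that, for all $u\ge0$,
\[PV(u)\le Pf_\theta(u+u_0)\le V(u)-c'(u+u_0)^{\theta-1/3}.\]
Integrate against $mP^k$ and sum over $k$. We get $c'\int(u+u_0)^{\theta-1/3}\eta(du)\le\int V\,dm<\infty$, which implies the upper bound.

Now suppose the bound held for some $\theta_2>\theta_*$, and choose $\theta_*<\theta<\theta_1<\min(\theta_2,\frac13)$. By~\eqref{eq:drift}, $Pf_{\theta_1}-f_{\theta_1}$ would be $\eta$-integrable, so $mP^kf_{\theta_1}$ would be bounded in $k$. As $\eta$ is locally finite, $mP^k$ tends to $0$ on bounded sets, and hence $mP^kf_\theta\to0$. On the other hand, for $u_0$ large, \eqref{eq:drift} and $P1\le1$ show that $V=(f_\theta-u_0^\theta)_+$ satisfies $PV\ge V$. So $mP^kf_\theta\ge\int V\,dm>0$, a contradiction.
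\end{proof}

Let $(\rho,B)$ be any subsequential limit of $(\rho^n,B^n)$. For $I=(x,y)$, put $I_t=(x+t,y-t)$. By locality, the $\sigma$-fields generated by $\rho_t|_{I_t}$ increase as $t\downarrow0$. Let $\Fr_I$ be the $\sigma$-field that they generate.

\begin{lemma}\label{lem:orth}
For every bounded open interval $I$ and every $v$, we have $\E[B_v(I)\,|\,\Fr_I]=0$.
\end{lemma}

\begin{proof}
By martingale convergence, it suffices to condition on $\rho_t|_{I_t}$ for a fixed $t$. Note that $\rho^n_t|_{I_t}$ depends only on the particles starting in $nI$.

We begin with $B_0$ and $B_++B_-$. Multiply the intensity of the particles of speed $v$ by $1+h_v/\sqrt n$, where $h_+=h_-$. Up to a dilation of space and time by a factor tending to $1$, this is a symmetric system with parameter $\frac14+O(n^{-1/2})$. By Theorem~\ref{thm:limit}, its limit is again the critical one. The likelihood ratio on $nI$ is bounded in $L^2$, and it converges jointly with $(\rho^n,B^n)$ to
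\[D=\exp\sum_v\big(h_vB_v(I)-\tfrac12p_vh_v^2|I|\big).\]
Hence $\E[XD]=\E[X]$ for each bounded continuous function $X$ of $\rho_t|_{I_t}$. Differentiating in $h_0$ and in $h_+=h_-$ settles these two combinations.

For $B_--B_+$, fix $\theta\in(\frac16,\theta_*)$. By Lemma~\ref{lem:response}, the left-hand side of~\eqref{eq:eta} is $O(z^\theta)$ as $z\downarrow0$. Hence $\frac12\int\eta([0,y])\,\alpha(dy)=1$. Substituting this for the constant $1$ in~\eqref{eq:dpsi}, we obtain
\begin{align*}
\partial(p_-\psi_-)(nt,z/n)={}&-\frac14\phi_0(nt,z/n)\int_0^{nt}e^{-zu/n}\eta(du)+\frac12\int_{nt}^\infty\eta([0,y])\,\alpha(dy)\\
&+\frac12\iint_{u<y\le nt}\big(1-e^{-z(u+y)/n}\big)\,\eta(du)\alpha(dy).
\end{align*}
For $\re z\ge0$, each of the three terms is at most $C(1+|z|)n^{-\theta}$ in modulus. This follows from Lemma~\ref{lem:response}, together with Lemma~\ref{lem:asymp} for the first term, $\bar\alpha(y)=O(y^{-1/3})$ for the second, and $\int_0^{nt}y\,\alpha(dy)=O(n^{2/3})$ for the third. Moreover $|\partial\phi_0|=|\partial\psi_0|\le\eta([0,nt])\le Cn^{1/3-\theta}$. Consequently, for all $v$ and $\re z,\re z'\ge0$,
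\[|\partial W^n_v(z,z')|\le C(1+|z|+|z'|)\,n^{2/3-\theta}.\]

Let $X_n=\int f\,d\rho_t^{n,v_1}\cdots d\rho_t^{n,v_k}$, with $f$ as in~\eqref{eq:moments} and supported in $(I_t)^k$. Formula~\eqref{eq:momentsn} holds for asymmetric weights as well. Differentiating it gives $\partial\E[X_n]=O(n^{2/3-\theta})=o(\sqrt n)$. Differentiating the law of the speeds instead gives
\[\partial\E[X_n]=r^{-1}\sqrt n\;\E\big[X_n\,(B^n_-(I)-B^n_+(I))\big].\]
By uniform integrability, $B_-(I)-B_+(I)$ is thus orthogonal to the limit $X$ of $X_n$. Since $\rho_t$ is atomless, the closed span of the constants and of these variables $X$ contains all polynomials in the integrals of test functions against $\rho_t|_{I_t}$. These integrals have exponential moments, so the polynomials are dense in $L^2(\sigma(\rho_t|_{I_t}))$. The lemma follows.
\end{proof}

It remains to pass from orthogonality to independence. We do so by cutting space into small intervals, a standard device in Tsirelson's theory of noises~\cite{tsirelson}.

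\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Fix $\delta>0$, and let $I^{(j)}=(j\delta,(j+1)\delta)$ and $\Fr_j=\Fr_{I^{(j)}}$ for $j\in\Z$. The pairs $(\Fr_j,B(I^{(j)}))$ are independent, since their discrete counterparts depend on disjoint parts of the Poisson process.

We claim that, up to null sets, $\rho$ is measurable with respect to $\Fr=\bigvee_j\Fr_j$. Let $s<\min(t,\delta/2)$. At rescaled time $s$, delete all particles within distance $s$ of $\delta\Z$, and let the others evolve. By Lemma~\ref{lem:stable}, the result at time $t$ converges, jointly with $\rho^n$, to an $\Fr$-measurable triple $\tilde\rho_t$. Let $K$ be a bounded open interval. By locality and the deletion property, the total variation of $\rho_t-\tilde\rho_t$ on $K$ is at most the mass deleted in $K^t$. By~\eqref{eq:dens}, this mass has expectation $O(s\cdot s^{-2/3})$. Letting $s\to0$ proves the claim.

Now let $Z=\exp(i\sum_v\int f_v\,dB_v)$, where the $f_v$ are compactly supported real step functions with dyadic breakpoints. For small dyadic $\delta$ we have $Z=\prod_je^{iY_j}$, with $O(1/\delta)$ factors, where $Y_j$ is a linear combination of the $B_v(I^{(j)})$ with bounded coefficients. Put $\xi_j=\E[e^{iY_j}|\Fr_j]-\E[e^{iY_j}]$. By Lemma~\ref{lem:orth}, $\E[Y_j|\Fr_j]=0$, so
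\[\|\xi_j\|_2\le\|e^{iY_j}-1-iY_j\|_2=O(\delta).\]
By independence, $\E[Z|\Fr]=\prod_j\E[e^{iY_j}|\Fr_j]$. This is a product of independent variables of modulus at most $1$, so
\[\operatorname{Var}\E[Z\,|\,\rho]\le\operatorname{Var}\E[Z\,|\,\Fr]\le\sum_j\|\xi_j\|_2^2=O(\delta).\]
Letting $\delta\to0$ gives $\E[Z|\rho]=\E[Z]$. Hence $\rho$ and $B$ are independent, for every subsequential limit.
\end{proof}

\subsection*{Remarks}
\begin{itemize}
\item The constants in~\eqref{eq:dens} are those predicted in~\cite{DRFP} and proved in~\cite{HST} for exponentially integrable spacings. Lemma~\ref{lem:asymp} shows that, at $p=1/4$ and for atomless spacings, a finite mean suffices.
\item In the critical window, $a_t(0)$ decreases to $2\max(\lambda,0)$ as $t\to\infty$. The mean density of static mass therefore tends to $\max(\lambda,0)^2$, so the phase transition is still present in the limit.
\item For fixed $p<1/4$, the static particles carry no mass in the limit. Their only effect on the moving mass is to multiply it by $\sqrt{1-4p}$, compared with the two-speed model.
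\item Independence between a scaling limit and the Gaussian limit of its input is typical of noise-sensitive models, such as critical percolation~\cite{BKS} and the critical two-dimensional stochastic heat flow~\cite{CD}. It is natural to ask whether the $\sigma$-fields $\Fr_I$ form a black noise in the sense of~\cite{tsirelson}. This is stronger than Theorem~\ref{thm:indep}, and we leave it open.
\item Lemma~\ref{lem:response} suggests that a further family of limits appears when $p_--p_+$ is of order $n^{-(2/3-\theta_*)}$. We have not proved this.
\end{itemize}

\end{document}
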